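\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\zint}{\mathcal{Z}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}

\title{Holomorphy of the adjoint $L$-function of $GL_5$}
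\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $GL_5$ over $\Q$. We prove that its completed adjoint $L$-function is entire. Over any number field we prove holomorphy away from eight rational points. For every $n$, we show that Dedekind's conjecture in degrees at most $n$ implies holomorphy for all cuspidal representations of $GL_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a cuspidal representation $\pi$ of $GL_n$, the function $L(z,\pi\times\tilde\pi)$ is expected to vanish at every non-trivial zero of the zeta function of the ground field. Equivalently, the adjoint $L$-function of $\pi$ should be entire. For $n=2$ this is due to Shimura and to Gelbart and Jacquet \cite{GJ}.

Jacquet and Zagier \cite{JZ} integrated the kernel of the trace formula against an Eisenstein series. This linked the problem to Dedekind's conjecture that $\zeta_E/\zeta_k$ is entire for every finite extension $E/k$. Flicker \cite{Fl} derived the first statement from the second when $\pi$ has a supercuspidal component. Without such a component one meets the continuous spectrum and the singular conjugacy classes. Yang overcame these for $n\le4$ \cite{Y1}, and proved the converse implication for all $n$ \cite{Y2}.

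In this paper we prove the implication for every $n$ and every cuspidal $\pi$. We then prove holomorphy unconditionally for $GL_5$ over $\Q$. Over a general number field eight rational points remain, and a pole at one of them would violate the Riemann hypothesis for that field.

Our method has a parallel in the work of Gurevich and Segal \cite{GS} on an integral for $G_2$ with a non-unique model, in the line of \cite{PSR}. There a non-factorizable expression yields an Euler factor because every one of its constituents does. An inaccessible local function is handled by convolving it with an auxiliary Hecke operator, until everything is explicit, and then inverting the convolution. We do something similar at one finite place. A convolution moves the support of the test function off the singular classes, and it is invertible on a space large enough to retain the whole local $L$-factor. The continuous spectrum is removed by the multipliers of \cite{BLZZ}. What is left is a sum over polynomials, each term of which carries a Dedekind zeta function.

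For $n=5$ we therefore need to control quintic fields, and we include a complete argument. It uses a Fourier coefficient of an Eisenstein series on $E_8$, following the treatment of cubic fields on $G_2$ by Jiang and Rallis \cite{JR}. As in \cite{GS}, the local integral is the Fourier transform of a height function, and we slice it by level sets. We compute only its two ends and never find a closed formula.

Direct integral representations of the adjoint $L$-function are due to Ginzburg \cite{Gi} for $GL_3$ and to Bump and Ginzburg \cite{BG} for $GL_4$. The first was used in \cite{HZ} to study the poles. For $GL_5$, Ginzburg and Hundley \cite{GH} proposed an integral built from an Eisenstein series on $E_8$ and noted the connection with \cite{JR}. Their unramified identity is neither used nor proved here. Earlier results on non-solvable quintic fields, under conditions on complex conjugation, are discussed in \cite{Cal}.

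\section{Preliminaries}

Let $k$ be a number field, $\A$ its ring of adeles, $\xi_k$ its completed zeta function and $\psi$ a non-trivial character of $k\bs\A$. At a finite place we write $\mO$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the order of the residue field.

\subsection{The adjoint $L$-function}
Let $G=GL_n$, with centre $Z$, act on row vectors. For a unitary cuspidal representation $\pi$ of $G(\A)$ put
\[
\Lambda(z,\pi,\Ad)=\Lambda(z,\pi\times\tilde\pi)/\xi_k(z).
\]
The completed function $\Lambda(z,\pi\times\tilde\pi)$ is holomorphic apart from simple poles at $0$ and $1$ \cite{JS,MW1}. Hence every pole of $\Lambda(z,\pi,\Ad)$ is a zero of $\xi_k$, and lies in the strip $0<\Real z<1$.

\subsection{Regular pairs}
Call a pair $(y,u)$, consisting of an invertible matrix and a vector, \emph{regular} if $y$ has $n$ distinct eigenvalues and $u$ is cyclic for $y$. The group $G$ acts freely on regular pairs by $(y,u)x=(x^{-1}yx,ux)$. The orbits correspond to the separable monic polynomials $a$ of degree $n$ with $a(0)\ne0$. Identify $E_a=k[T]/(a)$ with $k^n$ by the power basis. Then the orbit of $a$ is represented by $(\gamma_a,e)$, where $\gamma_a$ is multiplication by $T$ and $e=1$.

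\subsection{The group $E_8$}
Let $H$ be the split group of type $E_8$, and $P=MU$ the standard maximal parabolic subgroup with $M^{\rm der}=SL_4\times SL_5$. Let $\omega$ and $\lambda$ be the corresponding fundamental weight and coweight. Then $\langle\omega,\lambda\rangle=20$ and $\delta_P=|\omega|^{11}$. Let $w$ represent the longest Weyl element, which is $-1$. We write $W^P$ for the Weyl elements that keep the positive roots of $M$ positive.

The coweight $\lambda$ grades the Lie algebra $\h$, and $\dim U=104$. Under the principal $SL_2$ of $M$, the piece $\h_j$ splits into irreducible modules of the following dimensions $d$.
\[
\begin{array}{c|c|l}
j&\h_j\text{ as an }M^{\rm der}\text{-module}&d\\\hline
1&4\otimes10&10,8,6,6,4,4,2\\
2&6\otimes5&9,7,5,5,3,1\\
3&4\otimes5&8,6,4,2\\
4&1\otimes10&7,3\\
5&4\otimes1&4
\end{array}
\]
At a finite place put $X=q^{-s}$ and $Y=q^{-1/2}X$. Taking products over these twenty pairs $(j,d)$, define
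\[
A(X)=\prod\bigl(1-q^{-(d+1)/2}X^j\bigr),\qquad
A'(X)=\prod\bigl(1-q^{(d-1)/2}X^j\bigr).
\]
The table shows that $A$ has $44$ zeros $x$, with
\begin{equation}\label{zerosA}
\sum_x\log_q|x|=62,\qquad \log_q|x|\ge\tfrac12 .
\end{equation}
The zeros for which equality holds are those of $\prod_{j=2}^5(1-Y^j)$.

\subsection{Fourier coefficients}
A linear form $b$ on $\h_1=k^4\otimes\wedge^2k^5$ is a family $b_x$, $x\in k^4$, of alternating forms on $k^5$. It defines a character $\Psi_b$ of $U(k)\bs U(\A)$. Call $b$ \emph{generic} if it lies in the open $M$-orbit. This orbit is the complement of the zeros of an integral semi-invariant $\Disc$. For generic $b$, no $b_x$ with $x\neq0$ vanishes, and the locus in $\mathbb P^3$ where $b_x$ has rank $2$ is the spectrum of an \'etale quintic algebra. Every such algebra arises in this way \cite{WY,Bh}.

\begin{Lem}\label{opencell}
Let $F$ be $k$, a completion of $k$, or a residue field, and let $\Disc(b)\ne0$ in $F$. If $g\in H(F)$ is not in $PwU$, then $\Psi_b$ is non-trivial on $U\cap g^{-1}Pg$.
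\end{Lem}

\begin{proof}
By the Bruhat decomposition we may assume that $g$ is a Weyl element, after replacing $b$ by a translate. View $b$ as an element of $\h_{-1}$. Triviality of $\Psi_b$ then means that $b$ lies in the coordinate subspace $\h_{-1}\cap\Ad(g)^{-1}\mathfrak u$. We show that $\Disc$ vanishes on this subspace. This is a polynomial identity over $\Z$, so we may work over $\C$.

Since $\dim\h_0=\dim\h_{-1}$, a generic $b$ is a Richardson element of the opposite parabolic $\bar P$. Moreover $\bar P$ is its Jacobson--Morozov parabolic, and so contains its centralizer \cite[Chapter 5]{Car}. Hence $\bar P$ is the only conjugate of $P$ whose nilradical contains $b$. But $g^{-1}Pg\ne\bar P$.
\end{proof}

\subsection{The Eisenstein series}
Let $I(s)$ be the representation of $H(\A)$ obtained by unnormalized induction from $|\omega|^{s+11/2}$. Let $\mathcal E(g,f_s)=\sum_{P(k)\bs H(k)}f_s(\gamma g)$. It continues meromorphically for all smooth standard sections, with the same poles as for $K$-finite ones \cite{Lap,BK}. Put
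\[
\Sigma=\{\tfrac15,\tfrac14,\tfrac13,\tfrac25,\tfrac35,\tfrac23,\tfrac34,\tfrac45\}.
\]

\begin{Prop}\label{eis}
The series $\mathcal E(g,f_s)$ is holomorphic at every $s$ with $0\le\Real s<\frac12$ and $s+\frac12\notin\Sigma$.
\end{Prop}

The proof is in Appendix \ref{AppEis}.

\section{The Zeta Integral}

For $\varphi\in\pi$, $\varphi'\in\tilde\pi$ and $\Phi\in\Sch(\A^n)$ consider
\[
\zint(z)=\int_{Z(\A)G(k)\bs G(\A)}\varphi(x)\varphi'(x)\,|\det x|^z
\int_{k^\times\bs\A^\times}\sum_{u\in k^n\setminus0}\Phi(tux)|t|^{nz}\,d^\times t\,dx .
\]
For factorizable data, $\zint(z)$ is the product of the local Rankin--Selberg integrals $\zint_v(z)$. The quotient $\zint_v(z)/L(z,\pi_v\times\tilde\pi_v)$ is entire, and it equals $1$ for unramified data. For any $z_0$ it is non-zero at $z_0$ for some choice of $\Phi_v$ and of $K$-finite vectors \cite{JPSS,Ja}. We use this integral to prove the following.

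\begin{Thm}\label{main}
Let $\pi$ be a unitary cuspidal representation of $GL_5(\A)$. Then $\Lambda(z,\pi,\Ad)$ is holomorphic except possibly at those points of $\Sigma$ where $\zeta_k$ vanishes. In particular it is entire when $k=\Q$.
\end{Thm}

Most of the argument works in every rank.

\begin{Thm}\label{general}
Let $n\ge2$ and $0<\Real z_0<1$. Suppose that $\zeta_E/\zeta_k$ is holomorphic at $z_0$ for every extension $E/k$ of degree at most $n$. Then $\Lambda(z,\pi,\Ad)$ is holomorphic at $z_0$ for every unitary cuspidal representation $\pi$ of $GL_n(\A)$.
\end{Thm}

We state three intermediate results here and postpone their proofs. The first gives a second expansion of $\zint$, which is not an Euler product.

\begin{Thm}[Unfolding]\label{unfolding}
Let $h\in\Sch(G(\A))$ satisfy
\begin{equation}\label{kernel}
\varphi(x)\varphi'(x)=\sum_{\gamma\in G(k)}h(x^{-1}\gamma x).
\end{equation}
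Suppose that for some place $v_0$ the pair $(y_{v_0},u_{v_0})$ is regular whenever $h(y)\Phi(u)\ne0$. Then
\[
\zint(z)=\sum_a\zeta_{E_a}(z)\,C_a(z),
\]
where the $C_a$ are holomorphic for $\Real z>0$. After multiplication by $(z-1)^n$, the series converges locally uniformly in this half-plane.
\end{Thm}

The second shows that the regularity condition can be met at any unramified place, with no loss in the local $L$-factor.

\begin{Thm}[Auxiliary Place]\label{aux}
Let $v$ be a finite place at which $\pi$ is unramified. There are $f\in C_c^\infty(G(k_v))$, $\Phi_v\in\Sch(k_v^n)$, $\phi\in\pi_v$ and $\phi'\in\tilde\pi_v$ such that
\begin{enumerate}
\item $\pi_v(f)$ is the rank one operator $\langle\,\cdot\,,\phi'\rangle\phi$;
\item every pair in $\operatorname{supp}f\times\operatorname{supp}\Phi_v$ is regular;
\item for the data $\phi,\phi',\Phi_v$, the quotient $\zint_v(z)/L(z,\pi_v\times\tilde\pi_v)$ has no zero in $0<\Real z<1$.
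\end{enumerate}
\end{Thm}

The third supplies the hypothesis of Theorem \ref{general} for $n=5$.

\begin{Thm}\label{quintic}
Let $[E:k]\le5$, and let $z_0\notin\Sigma$ satisfy $0<\Real z_0<1$. Then $\zeta_E/\zeta_k$ is holomorphic at $z_0$.
\end{Thm}

Theorems \ref{unfolding} and \ref{aux} are proved in Sections \ref{SecUnf} and \ref{SecAux}. Theorem \ref{quintic} is proved in Section \ref{SecQui}, using the computation of Section \ref{SecUnr}.

\section{Unfolding}\label{SecUnf}

\begin{proof}[Proof of Theorem \ref{unfolding}]
For $\Real z\gg0$, equation \eqref{kernel} gives
\[
\zint(z)=\int_{G(k)\bs G(\A)}\sum_{\gamma,\;u\neq0}h(x^{-1}\gamma x)\Phi(ux)|\det x|^z\,dx .
\]
Regularity can be tested at $v_0$, so only regular pairs $(\gamma,u)$ contribute. Hence
\[
\zint(z)=\sum_aO_a(z),\qquad
O_a(z)=\int_{G(\A)}h(x^{-1}\gamma_ax)\Phi(ex)|\det x|^z\,dx .
\]
The estimates below apply equally to $|h|$ and $|\Phi|$, and so justify this rearrangement.

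To study $O_a$ we may assume that $h$ and $\Phi$ are factorizable at the finite places. Let $S$ be a finite set of places, containing the infinite ones, outside which they are the characteristic functions of $G(\mO)$ and $\mO^n$. Then $O_a=0$ unless the coefficients of $a$ lie in a fixed fractional ideal and, outside $S$, the polynomial $a$ is integral and $a(0)$ is a unit. Let $S_a$ consist of $S$ and the primes dividing $\disc a$.

At $v\notin S_a$, the local integral is a sum over the $\gamma_a$-stable lattices $\mO^nx^{-1}$ that contain $e$. These are the fractional ideals of $E_a\otimes k_v$ containing $1$. Thus the integral is the Euler factor of $\zeta_{E_a}$ at $v$, and
\[
O_a(z)=\zeta^{S_a}_{E_a}(z)\,O_{a,S_a}(z),
\]
where $O_{a,S_a}$ is the integral over the places in $S_a$.

Let $\|a\|\ge1$ be the archimedean size of the coefficients of $a$. Then $|S_a|\ll1+\log\|a\|$. By Lemma \ref{estimate} and the product formula, $O_{a,S_a}$ is holomorphic for $\Real z>0$. On compact sets it is $O(\|a\|^{-N})$ for every $N$. The convexity bound shows that $(z-1)^n\zeta_{E_a}^{S_a}(z)$ is at most a fixed power of $2\|a\|$ on the same sets. Since $a$ ranges over a lattice, the series converges as claimed. We take $C_a$ to be $O_{a,S_a}$ times the reciprocals of the omitted Euler factors.
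\end{proof}

\section{Derivation of the Main Theorem from Theorems \ref{unfolding}, \ref{aux} and \ref{quintic}}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\xi_k$ vanish to order $m\geq1$ at $z_0$. We must show that $\Lambda(z,\pi\times\tilde\pi)$ vanishes there to order at least $m$.

Fix a finite place $v_0$ at which $\pi$ is unramified, and take there the data of Theorem \ref{aux}. At the other places take $K$-finite data, almost all unramified, for which $\zint_v/L$ is non-zero at $z_0$. This gives $\varphi,\varphi',\Phi$ with
\begin{equation}\label{sameorder}
\ord_{z_0}\zint=\ord_{z_0}\Lambda(z,\pi\times\tilde\pi).
\end{equation}
Since the $\pi_v$ are irreducible and admissible, the function at $v_0$ can be completed to $f=\otimes f_v\in C_c^\infty(G(\A))$ with $\pi(f)=\langle\,\cdot\,,\varphi'\rangle\varphi$.

Let $\chi$ be the central character of $\pi$. We use the isolation theorem of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.1 and \S3]{BLZZ}. It applies when $\pi$ is not nearly equivalent to a constituent of an Eisenstein series, which holds here by \cite{JS}. It provides a Schwartz function $f'$ with $\pi(f')=\pi(f)$, whose action on $L^2(G(k)\bs G(\A),\chi)$ has image in the near equivalence class of $\pi$. The function $f'$ is obtained by a multiplier acting at infinity and at finitely many unramified places, and these may be taken outside any given finite set. So we may keep the component at $v_0$. By strong multiplicity one, the kernel of $f'$ is $\varphi(x)\varphi'(y)$.

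Let $\mathcal D$ be a fundamental domain for $k^\times\bs\A^\times$ of the form $\R_{>0}\times(\text{a relatively compact set})$. Let $\eta\in C_c^\infty(\R_{>0})$ satisfy $\eta(1)=1$, and put
\[
h(y)=\eta(|\det y|)\int_{\mathcal D}f'(ty)\chi(t)\,d^\times t .
\]
This is a Schwartz function satisfying \eqref{kernel}. Regularity is preserved by scalars, so Theorem \ref{unfolding} applies.

Each $\zeta_{E_a}$ is a product of zeta functions of extensions of degree at most $n$. By hypothesis it vanishes at $z_0$ to order at least $m$. The same is then true of the locally uniformly convergent sum $\zint$, and we conclude by \eqref{sameorder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorems \ref{general} and \ref{quintic}. The Riemann zeta function has no zero in the interval $(0,1)$.
\end{proof}

\section{Computation at the Auxiliary Place}\label{SecAux}

We drop the index $v$. Let $B=TN$ and $\bar B$ be the upper and lower triangular subgroups of $G$, and $K_1$ the first principal congruence subgroup. Being generic and unramified, $\pi$ is an irreducible normalized principal series:
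\[
\pi=\Ind_{\bar B}^G(\chi_1,\dots,\chi_n),\qquad
\tilde\pi\cong\Ind_B^G(\chi_1^{-1},\dots,\chi_n^{-1}).
\]
We order the numbers $\alpha_i=\chi_i(\varpi)$ so that $|\alpha_1|\ge\dots\ge|\alpha_n|$.

Let $\phi$ and $\phi'$ be the $K_1$-fixed vectors supported on $\bar BK_1$ and $BK_1$ respectively, with value $1$ at the identity. Let $\Phi$ be the characteristic function of $u_0+\varpi\mO^n$, where $u_0=(1,\dots,1)$.

For a dominant coweight $\nu$, let $\mathsf T_\nu$ be the bi-$K_1$-invariant probability measure on $K_1\varpi^\nu K_1$. Then $\mathsf T_\nu*\mathsf T_{\nu'}=\mathsf T_{\nu+\nu'}$. Fix a strictly dominant coweight $\rho$.

\begin{Lem}\label{regsupp}
If $\nu$ is strictly dominant, every pair in $\operatorname{supp}\mathsf T_\nu\times\operatorname{supp}\Phi$ is regular.
\end{Lem}

\begin{proof}
By Hensel's lemma and induction on $n$, an element of $K_1\varpi^\nu K_1$ is $K_1$-conjugate to an element of $\varpi^\nu(T\cap K_1)$; compare \cite{Cas2}. Its eigenvalues therefore have distinct valuations, and it has an eigenbasis congruent to the standard basis modulo $\varpi$. In this basis the coordinates of any $u\equiv u_0$ are units, so $u$ is cyclic.
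\end{proof}

Thus convolution with $\mathsf T_\rho$ produces regular support. We now undo its effect on $\pi$.

\begin{Prop}\label{invert}
There are $r\ge1$ and a polynomial $\mathsf P$ in the $\mathsf T_\nu$ such that $\pi(\mathsf T_{r\rho}*\mathsf P)=\langle\,\cdot\,,\phi'\rangle\phi$.
\end{Prop}

\begin{proof}
Write $\pi^{K_1}=\pi_+\oplus\pi_0$, where $\mathsf T_\rho$ is invertible on $\pi_+$ and nilpotent on $\pi_0$. Both summands are stable under all the $\mathsf T_\nu$. Choose $r$ such that $\mathsf T_{r\rho}$ kills $\pi_0$.

Let $\mathcal A$ be the algebra of operators on $\pi_+$ generated by the $\mathsf T_\nu$. It is finite dimensional, so it contains the inverse of $\mathsf T_{r\rho}$. Hence every element of $\mathcal A$, extended by zero, has the form $\pi(\mathsf T_{r\rho}*\mathsf P)$.

By the canonical lifting \cite[\S4.1]{Cas1}, $\pi_+$ is isomorphic to the Jacquet module $\pi_N$, with $\mathsf T_\nu$ acting as $\varpi^\nu$. So $\mathcal A$ is the image of $R=\C[X_*(T)]$ in the endomorphisms of $\pi_N$. This module is also the space of Iwahori-fixed vectors. It has dimension $n!$, and by the Bernstein presentation it is generated over $R$ by the spherical vector.

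After the usual twist by $\delta_B^{1/2}$, the module is killed by a maximal ideal $\mathfrak m$ of $R^{S_n}$. Since $R/\mathfrak mR$ has dimension $n!$, we obtain $\pi_+\cong\mathcal A\cong R/\mathfrak mR$. This ring is a complete intersection, so each of its local factors has a one-dimensional socle.

The support of $\mathsf T_\nu\phi$ lies in $\bar BK_1$, and evaluation at the identity gives
\[
\mathsf T_\nu\phi=(\chi_1,\dots,\chi_n)(\varpi^\nu)\,\delta_B^{1/2}(\varpi^\nu)\,\phi .
\]
The same computation, with $B$ and $\bar B$ exchanged, shows that $\phi'$ is an eigenvector of the transposed operators with the same eigenvalues. These eigenvalues are non-zero. Hence $\phi\in\pi_+$, and $\phi'$ annihilates $\pi_0$.

Let $\sigma$ generate the socle of the corresponding local factor of $\mathcal A$. It acts on $\pi_+$ with rank one. The images of $\sigma$ and of its transpose are the unique eigenlines with these eigenvalues, namely $\C\phi$ and $\C\phi'$. So $\sigma$ is a non-zero multiple of $\langle\,\cdot\,,\phi'\rangle\phi$.
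\end{proof}

\begin{proof}[Proof of Theorem \ref{aux}]
Take $f=\mathsf T_{r\rho}*\mathsf P$. It is a combination of the $\mathsf T_\nu$ with $\nu$ strictly dominant. So (1) and (2) follow from Proposition \ref{invert} and Lemma \ref{regsupp}.

For (3) we use the theorem of Li, Liu, Su and Sun \cite{LLSS}. For principal series induced from $\bar B$ with characters $(\chi_i)$ and $(\chi'_j)$, it states that the integral over the open $G$-orbit in $\bar B\bs G\times\bar B\bs G\times k_v^n$ equals
\[
\pm\prod_{i+j\le n}\gamma(z,\chi_i\chi'_j,\psi)
\]
times the Rankin--Selberg integral of the Jacquet--Whittaker functions. In our case $\chi'_j=\chi_{n+1-j}^{-1}$. Up to a factor with no zeros or poles, which depends on the base point, the open orbit integral is
\[
\int_G\phi(x)\phi'(x)\Phi(u_0x)|\det x|^z\,dx .
\]
We have $\bar BK_1\cap BK_1=TK_1$, and $\Phi$ restricts the $T$-component to $T\cap K_1$. So this integral equals $\vol(K_1)$. Therefore, up to a factor with no zeros or poles,
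\[
\frac{\zint_v(z)}{L(z,\pi\times\tilde\pi)}
=\prod_{i\ge j}\Bigl(1-\frac{\alpha_i}{\alpha_j}q^{-z}\Bigr)
\prod_{i>j}\Bigl(1-\frac{\alpha_i}{\alpha_j}q^{z-1}\Bigr).
\]
Since $|\alpha_i/\alpha_j|\le1$ for $i\ge j$, no factor vanishes in $0<\Real z<1$.
\end{proof}

\section{Unramified Computation}\label{SecUnr}

We turn to $H=E_8$. Fix a quintic field $E/k$ and a generic $b$ attached to it. In this section $v$ is a finite place outside a sufficiently large finite set. In particular $b$ has generic reduction, $\psi_v$ has conductor $\mO$, and the residue characteristic is large.

Again we drop $v$. Let $K_1$ now denote the first congruence subgroup of $H(\mO)$, let $f_s^0$ be the normalized spherical section, and let $\vol U(\mO)=1$. Let $r$ be the number of primes of degree one of $E$ above $v$. Put
\[
J(X)=\int_Uf_s^0(wu)\overline{\Psi_b(u)}\,du .
\]

\begin{Thm}\label{unramified}
We have $J(X)=A(X)/Q(Y)$, where $Q\in\Q[Y]$ has degree four, divides $\prod_{j=2}^5(1-Y^j)$, and satisfies $Q(Y)\equiv1-(r-1)Y\pmod{Y^2}$.
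\end{Thm}

Define $\mathcal M(s):I(s)\to I(-s)$ by $\mathcal M(s)f(g)=\int_Uf(wug)\,du$. The Gindikin--Karpelevich formula gives
\begin{equation}\label{GK}
\mathcal M(s)f_s^0=\frac{A(X)}{A'(X)}\,f_{-s}^0 .
\end{equation}

\begin{Lem}\label{Mhol}
The operator $\mathcal M(s)$ is holomorphic for $\Real s<0$.
\end{Lem}

\begin{proof}
This is a form of Rallis's argument. Put $\mu_s=s\omega-\rho_M$. The Bruhat cells contribute the exponents $w'\mu_s$, for $w'\in W^P$, to the Jacquet module of $I(s)$. The open cell is the one with $w'\omega=-\omega$.

Suppose there is a pole at $s_0$, with $\sigma=\Real s_0<0$. The leading coefficient, evaluated at the identity, is a non-zero functional with exponent $\mu_{-s_0}$. It kills the sections supported in the open cell, because on these the integral is entire. So $\mu_{-s_0}$ is the exponent of another cell. Taking real parts and pairing with $\lambda$ gives
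\[
20|\sigma|=\sigma\langle w'\omega,\lambda\rangle-\langle w'\rho_M,\lambda\rangle
\]
for some $w'\in W^P$ with $w'\omega\ne-\omega$. But $\langle w'\omega,\lambda\rangle>-20$ and $\langle w'\rho_M,\lambda\rangle\ge0$, a contradiction.
\end{proof}

Put $t=\lambda(\varpi)$ and $\Psi'(u)=\Psi_b(t^{-1}ut)$. On $U(\mO)$ this is the inflation of a generic character of $U(\F_q)$. As in \cite{BM}, we pass to the finite group through the identification $I(s)^{K_1}=\C[P(\F_q)\bs H(\F_q)]$. By Lemma \ref{opencell}, the $(U(\mO),\Psi')$-eigenspace in it is a line. It is spanned by the section $f^*$ with support $PwU(\mO)$ and $f^*(w)=1$. Hence $\mathcal M(s)f^*=\gamma(s)f^*$ for a scalar function $\gamma$.

\begin{Prop}\label{FE}
The function $J$ is a Laurent polynomial, and
\[
\gamma(s)=\frac{A(X)}{A'(X)}\cdot\frac{X^{40}J(X^{-1})}{J(X)} .
\]
\end{Prop}

\begin{proof}
Let $\epsilon$ be the projector onto the $(U(\mO),\Psi')$-eigenvectors. The translate $t\cdot f_s^0$ is fixed by $K_1\cap\bar P$. By the Iwahori factorization, $\epsilon(t\cdot f_s^0)$ is fixed by $K_1$. So it equals $c(s)f^*$, where
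\[
c(s)=\int_{U(\mO)}f_s^0(wut)\overline{\Psi'(u)}\,du
\]
is a Laurent polynomial in $X$.

The Jacquet integral with respect to $\Psi'$ is unchanged by $\epsilon$, and it takes the value $1$ on $f^*$. Hence $c(s)$ is also given by the same integral over all of $U$. Conjugating $u$ by $t$ gives $c(s)=q^{-110}X^{-20}J(X)$. Finally $\mathcal M(s)$ commutes with $\epsilon$ and $t$, so \eqref{GK} gives $c(s)\gamma(s)=c(-s)A(X)/A'(X)$.
\end{proof}

The two ends of $J$ are computed in Appendix \ref{AppEnds}, with the following result.

\begin{Prop}\label{ends}
The function $J$ is a polynomial in $Y$ with rational coefficients, and $A/J\equiv1-(r-1)Y\pmod{Y^2}$. Moreover $|\gamma(s)|\to q^{-60}$ as $s\to+\infty$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{unramified}]
Let $X\to0$ in Proposition \ref{FE}. We find that $J$ has degree $40$ in $X$, with leading coefficient of absolute value $q^{-60}$. Since $J(0)=1$, its zeros satisfy $\sum\log_q|x|=60$.

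For $|x|>1$ put
\[
m(x)=\ord_xA,\qquad n(x)=\max(0,\ \ord_xJ-\ord_{1/x}J).
\]
The polynomial $A'$ has no zeros in this region. So Lemma \ref{Mhol} and Proposition \ref{FE} give $n(x)\le m(x)$. Clearly $\sum n(x)\le40$. By \eqref{zerosA},
\[
60\le\sum n(x)\log_q|x|
=62-\sum\bigl(m(x)-n(x)\bigr)\log_q|x|
\le62-\tfrac12\Bigl(44-\sum n(x)\Bigr)\le60 .
\]
Equality holds throughout. Thus $\sum n(x)=40$, so $J$ divides $A$, and the four zeros of $Q=A/J$ lie on $|X|=q^{1/2}$. The remaining assertions follow from Proposition \ref{ends}.
\end{proof}

\section{Quintic Fields}\label{SecQui}

\begin{proof}[Proof of Theorem \ref{quintic}]
If the Galois closure of $E$ is solvable, the result is due to Uchida and van der Waall \cite{Uc,vdW}. So let $E$ be quintic, with group $A_5$ or $S_5$. By the functional equations we may assume that $z_0=s_0+\frac12$ with $0\le\Real s_0<\frac12$.

Let $S$ be a finite set of places outside which Theorem \ref{unramified} holds. By Lemma \ref{opencell}, only the open cell contributes to the Fourier coefficient of $\mathcal E$ along $(U,\Psi_b)$. This coefficient is therefore the product of the local Jacquet integrals.

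Outside $S$ take the spherical section. In $S$ take non-negative standard sections with small support around $w$. The product $J_S(s)$ of their integrals is entire and non-zero at $s_0$. Put
\[
\mathcal Q(s)=\prod_{v\notin S}Q_v(q_v^{-s-1/2})^{-1}.
\]
By Theorem \ref{unramified}, up to a non-zero constant,
\[
\mathcal Q(s)=J_S(s)^{-1}\prod_{(j,d)}\zeta_k^S\Bigl(js+\frac{d+1}2\Bigr)
\int_{U(k)\bs U(\A)}\mathcal E(u,f_s)\overline{\Psi_b(u)}\,du .
\]
So $\mathcal Q$ is meromorphic on $\C$. By Proposition \ref{eis} it is holomorphic at $s_0$, except for a possible simple pole when $s_0=0$, which comes from the pair $(j,d)=(2,1)$.

Let $g_v\in S_5$ be the Frobenius class. Let $D_v(Y)=\det(1-Yg_v)$, computed on the four-dimensional part of the permutation representation. Then
\[
\frac{\zeta_E^S}{\zeta_k^S}\bigl(s+\tfrac12\bigr)=\mathcal Q(s)\mathcal R(s),\qquad
\mathcal R(s)=\prod_{v\notin S}\frac{Q_v}{D_v}(q_v^{-s-1/2}).
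\]
In particular $\mathcal R$ is meromorphic. We claim that it has neither zeros nor poles in $\Real s\ge0$.

The polynomials $Q_v$ and $D_v$ have the same linear term, so $Q_v/D_v=1+c_vY^2+O(Y^3)$ uniformly in $v$. This proves the claim for $\Real s>0$.

For the boundary we compare densities, in the manner of \cite{Cal}. The polynomial $\prod_{j=2}^5(1-Y^j)$ has eleven rational divisors of degree four with constant term $1$. Sorting them by their linear terms leaves the following possibilities.
\[
\begin{array}{c|ccccccc}
\text{cycle type of }g_v&1&(3)&(2)&(2,2)&(3,2)&(4)&(5)\\\hline
\text{size of the class}&1&20&10&15&20&30&24\\
c_v&0&0&0,2&0,2&0,1,2&-2,0&-1,0,1\\
\beta(g_v)&0&0&1&1&1&-1&0
\end{array}
\]
The last row defines a class function $\beta$. We have $|c_v-\beta(g_v)|\le1$, and the difference vanishes in the first two columns. The other primes have density $\delta=99/120$ for $S_5$, and $\delta=39/60$ for $A_5$. The mean of $\beta$ is $\bar\beta=15/120$ and $15/60$ respectively. In both cases $\delta+\bar\beta<1$.

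Artin $L$-functions are holomorphic and non-zero on the line $\Real z=1$, apart from the pole of the trivial character at $1$. Hence, for fixed real $y$ and $\sigma\to0^+$,
\[
\bigl|\log|\mathcal R(\sigma+iy)|\bigr|
\le\Bigl|\sum_vc_vq_v^{-1-2\sigma-2iy}\Bigr|+O(1)
\le(\delta+\bar\beta)\log\frac1\sigma+O(1).
\]
The order of $\mathcal R$ at $iy$ is thus an integer of absolute value less than $1$. This proves the claim.

The Euler factors in $S$ have no zeros or poles for $\Real z>0$. So $\zeta_E/\zeta_k$ is holomorphic at $z_0$ if $z_0\ne\frac12$, and has at most a simple pole at $\frac12$. Its order at $\frac12$ is even by the functional equations, so there is no pole there either.
\end{proof}

\begin{Remark}
The points of $\Sigma$ enter only through Proposition \ref{eis}. We have not excluded poles there for a field whose zeta function vanishes on $\Sigma$.
\end{Remark}

\section{Application: Symmetric Powers for $GL_2$}

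Let $\tau$ be a cuspidal representation of $PGL_2$ over $\Q$ which is not dihedral, tetrahedral or octahedral. It may, for instance, come from a Maass form. Then $\Sym^4\tau$ is a cuspidal representation of $GL_5$ \cite{Kim,KS}, and it is the correct transfer at every place \cite{He}. The adjoint of $\Sym^4$ is $\Sym^2\oplus\Sym^4\oplus\Sym^6\oplus\Sym^8$. Theorem \ref{main} therefore gives the following.

\begin{Cor}
The product $\prod_{i=1}^4\Lambda(z,\tau,\Sym^{2i})$ is entire.
\end{Cor}

\appendix

\section{Estimates for the Local Integrals}

Let $F=k_v$. For a matrix or a polynomial, $\|\cdot\|$ denotes the maximum of $1$ and the absolute values of its coefficients.

\begin{Lem}\label{estimate}
Let $\sigma$ range over a compact subset of $(0,\infty)$, and put
\[
\mathcal I(a)=\int_{G(F)}|h(x^{-1}\gamma_ax)\Phi(ex)|\,|\det x|^\sigma\,dx .
\]
There is an exponent $\kappa$, depending only on $n$ and the compact set, with the following properties.
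\begin{enumerate}
\item If $v$ is finite and $h,\Phi$ are Schwartz functions, then $\mathcal I(a)\le C|\disc a|^{-\kappa}$. For unramified data $C$ is independent of $v$.
\item If $v$ is infinite and $h,\Phi$ are rapidly decreasing, then $\mathcal I(a)\le C_N|\disc a|^{-\kappa}\|a\|^{-N}$ for every $N$.
\end{enumerate}
\end{Lem}

\begin{proof}
Restrict to the $x$ for which $y=x^{-1}\gamma_ax$ has $\|y\|\le L$. Then $\|a\|\ll L^n$. Call a quantity \emph{moderate} if it is bounded by a constant times a fixed power of $L\max(1,|\disc a|^{-1})$. All constants below are uniform in $v$ for unramified data.

Let $x(y,u)$ be the matrix with rows $u,uy,\dots,uy^{n-1}$. It satisfies $x(y,u)\,y=\gamma_a\,x(y,u)$. Consider the polynomials $\det x(y,u)$ in $y$, for $u\in\{0,\dots,n\}^n$. They have no common zero where the discriminant of $y$ is non-zero. By the Nullstellensatz over $\Q$, there is therefore a $u$ for which $x(y,u)$ and its inverse have moderate norm. So our domain lies in $\mathcal T\mathcal X$, where $\mathcal T=(F[T]/(a))^\times$ is the centralizer of $\gamma_a$ and $\mathcal X$ is a ball of moderate radius in $G(F)$.

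Let $\mathcal T_1\subset\mathcal T$ be the maximal compact subgroup if $v$ is finite. If $v$ is infinite, let it be the set where all conjugates have absolute value in $[\frac12,2]$. Normalize the measure so that $\vol\mathcal T_1=1$.

The Vandermonde matrix of $a$ and its inverse are moderate. Hence the coordinate norm and the natural norm on $F[T]/(a)$ agree up to a moderate factor. In particular $\mathcal T_1\mathcal X$ lies in a ball of moderate radius, and so has moderate volume.

Every non-negative function $\theta$ supported in $\mathcal T\mathcal X$ satisfies
\[
\int_G\theta\le\int_{\mathcal T_1\mathcal X}\int_{\mathcal T}\theta(tx)\,dt\,dx .
\]
For $x\in\mathcal T_1\mathcal X$, the Tate integral $\int_{\mathcal T}|\Phi(etx)|\,|\det tx|^\sigma dt$ converges because $\sigma>0$. It is moderate, by the comparison of norms. So our part of $\mathcal I(a)$ is at most a moderate multiple of the supremum of $|h|$ on it.

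At a finite place $L$ is fixed, and it equals $1$ for unramified data. This gives (1). At an infinite place we sum over dyadic ranges of $\|y\|$. The rapid decrease of $h$ and the bound $\|a\|\ll\|y\|^n$ give (2).
\end{proof}

\section{Poles of the Eisenstein Series}\label{AppEis}

\begin{proof}[Proof of Proposition \ref{eis}]
Eisenstein series induced from the discrete spectrum are holomorphic on the unitary axis \cite[Chapter VI]{MW2}. So let $0<\Real s<\frac12$. The condition $s+\frac12\notin\Sigma$ says that $j(s+\frac12)\notin\Z$ for $j\le5$. Since $d\equiv j+1\pmod2$ in our table, it follows that $\langle\mu_s,\alpha^\vee\rangle\notin\Z$ for every root $\alpha$ of $U$.

We first show that $I_v(s)$ is irreducible at every finite place; compare \cite{HS}. Its Aubert dual \cite{Au} is the standard module induced from a twist of the Steinberg representation of $M$. By \cite{CS,HM,HO}, this module is irreducible exactly when the product of its Langlands--Shahidi factors $L(1-js,\mathrm{St},r_j)$ is finite. That product is $A(X^{-1})^{-1}$, which is finite by \eqref{zerosA}.

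Near the given point, every $K$-finite standard section is therefore a combination, with holomorphic coefficients, of Hecke translates of sections that are spherical at all finite places. It suffices to treat the latter.

The series is concentrated on the Borel subgroup, so any pole is a pole of its constant term along that subgroup \cite[I.4.10]{MW2}. This constant term is a sum over $w'\in W^P$. Up to a constant, each term is an archimedean intertwining operator multiplied by
\[
c_{w'}(s)=\prod_{\alpha>0,\ w'\alpha<0}
\frac{\zeta_k(\langle\mu_s,\alpha^\vee\rangle)}{\zeta_k(\langle\mu_s,\alpha^\vee\rangle+1)} .
\]
The archimedean operator is a product of rank one operators at non-integral points, so it is holomorphic. The numerators of $c_{w'}$ are holomorphic for the same reason.

For the denominators we use the principal $SL_2$, as Hegde does \cite{Heg}. Write $\langle\mu_s,\alpha^\vee\rangle=js+m$, and let $n_j(m)$ be the number of roots in the product with given $j$ and $m$. This set of roots is stable under subtracting simple roots of $M$. So its span is stable under the principal lowering operator of $M$. That operator raises $m$ by one, and it is injective for $m<0$. Hence $n_j(m)\le n_j(m+1)$ for $m<0$, and in
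\[
c_{w'}(s)=\prod_{j,m}\zeta_k(js+m)^{\,n_j(m)-n_j(m-1)}
\]
negative exponents occur only for $m\ge1$. The corresponding zeta values are non-zero.
\end{proof}

\section{The Two Ends of $J$}\label{AppEnds}

We prove Proposition \ref{ends}.

\subsection{The first coefficient}
Write $f_s^0(wu)=(q^{-11/2}X)^{\ell(u)}$. The integer $\ell(u)$ depends only on the coset $uU(\mO)$. By \eqref{GK}, the generating series of the volumes of the level sets of $\ell$ is $A/A'$. Thus $\ell\ge0$, each level consists of finitely many cosets, and level $0$ is $U(\mO)$.

The level sets are stable under conjugation by $\lambda(\mO^\times)$. So the sum of $\overline{\Psi_b}$ over the cosets of any level is Galois invariant, and hence rational. As $q^{-11/2}X=q^{-5}Y$, we get $J\in\Q[Y]$ and $J(0)=1$.

Let $\mathrm{Gr}=1+q+2q^2+2q^3+2q^4+q^5+q^6$ be the number of planes in $\F_q^5$. From $A/A'$, the number of cosets of level $1$ is
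\[
\sum_d\bigl(q^{5+d/2}-q^{5-d/2}\bigr)=(q^4-1)\,\mathrm{Gr},
\]
where $d$ runs over the row $j=1$ of the table.

This is also the number of non-zero tensors $x\otimes(y\wedge y')$ in $\h_1(\F_q)$. These tensors form the orbit of a root vector under $M^{\rm der}(\F_q)$. The corresponding conjugates of the root element with parameter $\varpi^{-1}$ have level $1$, and they lie in distinct cosets. They therefore exhaust level $1$.

Fix the line through $x$. The character sum over the tensors with first factor in this line is $q\,i_x-\mathrm{Gr}$, where $i_x$ is the number of planes isotropic for $b_x$. We have
\[
i_x=\begin{cases}(1+q^2)(1+q+q^2+q^3)&\text{if }b_x\text{ has rank }4,\\ \mathrm{Gr}-q^6&\text{if }b_x\text{ has rank }2.\end{cases}
\]
So the sum is $-1-q^2$ in the first case and $q^5-1-q^2$ in the second. The second case occurs for exactly $r$ lines. The total is
\[
rq^5-(1+q^2)(1+q+q^2+q^3)=(r-1)q^5-\sum_dq^{5-d/2}.
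\]
Hence $J\equiv1+(r-1)Y-\sum_dq^{-(d+1)/2}X$ modulo $X^2$, which gives $A/J\equiv1-(r-1)Y$.

\subsection{The last coefficient}
As $s\to+\infty$, only $U(\mO)$ contributes to $\mathcal M(s)$. So $\gamma(s)\to q^{-104}\theta$, where $\theta$ is the eigenvalue on $f^*$ of the operator
\[
f\longmapsto\sum_{u\in U(\F_q)}f(wu\,\cdot\,)
\]
on $\C[P(\F_q)\bs H(\F_q)]$. Since $M$ has $16$ positive roots, this operator is $q^{-16}$ times the longest element $T_w$ of the Hecke algebra of $H(\F_q)$.

The eigenspace containing $f^*$ is a line, so $f^*$ lies in a single irreducible constituent $\varrho$, which is unipotent. Let $a_\varrho$ and $A_\varrho$ be the valuation and the degree of its dimension as a polynomial in $q$. By Springer's formula, $T_w^2$ acts on $\varrho$ as $q^{240-a_\varrho-A_\varrho}$ \cite[\S\S9.2, 9.4]{GP}.

By construction $\varrho$ occurs in the generalized Gelfand--Graev representation attached to $b$, whose nilpotent orbit has dimension $208$. For large residue characteristic, Lusztig's theorem \cite[Theorem 11.2]{Lu} then shows that $A_\varrho$ is at least half this dimension. On the other hand $A_\varrho\le\dim U=104$, because $\varrho$ is induced from $P$. So $A_\varrho=104$.

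The unipotent characters of $E_8$ with $A_\varrho=104$ form a single family, and this family has $a_\varrho=16$ \cite[\S13.9]{Car}. Thus $|\theta|=q^{60-16}=q^{44}$, and $|\gamma(s)|\to q^{-60}$. \qed

\end{document}
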